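# The sharp exponent in Buffon's needle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^2$ be an Ahlfors regular set whose Jones $\beta$-numbers are bounded below at every point and scale. We prove that the Favard length of its $\delta$-neighbourhood is $(\log 1/\delta)^{-1}$, up to a power of $\log\log 1/\delta$. In particular, the $N$-th generation of the four-corner Cantor set has Favard length $N^{-1+o(1)}$, as conjectured.

## 1. Introduction

For $E\subset\mathbb R^2$, let $E(\delta)$ be the closed $\delta$-neighbourhood, and put
$$\operatorname{Fav}(E)=\int_0^\pi|\operatorname{proj}_\theta E|\,d\theta,\qquad \beta_E(z,r)=\inf_{\text{lines }\ell}\ \sup_{z'\in E\cap B(z,r)}\frac{\operatorname{dist}(z',\ell)}r .$$

Villa [V], extending a theorem of Bishop and Jones, showed that square summability of $\beta$-numbers characterises the tangent points of lower regular sets. We consider the opposite extreme, where the $\beta$-numbers are never small. Such a set has no tangents. If it is Ahlfors regular, Besicovitch's projection theorem gives $\operatorname{Fav}(E(\delta))\to0$. The *Favard length problem*, or Buffon's needle problem [PS], asks for the rate.

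**Previous results.** Let $\mathcal K_N$ be the $N$-th generation of the four-corner Cantor set, and let $\delta=2^{-N}$.

- Mattila [M1] proved the lower bound $c/N$ for all Ahlfors regular sets. Bateman and Volberg [BV] proved $\operatorname{Fav}(\mathcal K_N)\ge c(\log N)/N$.
- Peres and Solomyak [PS] gave the first upper bound for $\operatorname{Fav}(\mathcal K_N)$. Nazarov, Peres and Volberg [NPV] obtained $N^{-1/6+\epsilon}$. The best bound so far is Marshall's $N^{-1/5+\epsilon}$ [Ma]. The conjectured bound is $N^{-1+\epsilon}$; see [D, §1.3].
- Power laws are known for the Sierpiński gasket and certain product sets [BoV1, LZ, BLV]. For general homogeneous self-similar sets without rotations, the known bound is $\exp(-c\sqrt{\log N})$ [BoV2].
- Dąbrowski [D] proved a bound for all Ahlfors regular sets. For $\mathcal K_N$ it gives a negative power of $\log\log\log N$.
- The rate $1/N$ is known for random constructions [PS, CDD]. For each $a<1$, a specially designed self-similar set with rate $O(N^{-a})$ is constructed in [JMMR].

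**Theorem 1.** *Let $E\subset\mathbb R^2$ be compact with diameter $1$, and let $\mu=\mathcal H^1|_E$. Suppose that for all $z\in E$ and $0<r\le1$,*
$$A^{-1}r\le\mu(B(z,r))\le Ar,\qquad \beta_E(z,r)\ge A^{-1}.\tag{1}$$
*Then for all $N\ge2$,*
$$\frac{c(A)}N\le\operatorname{Fav}\big(E(2^{-N})\big)\le C(A)\,\frac{(\log N)^{60}}N .$$

The upper bound is new; the lower bound is Mattila's. The exponent $60$ is not optimised, but by [BV] it cannot be smaller than $1$.

**Corollary 2.** *The same bounds hold for every planar self-similar set of dimension one that satisfies the open set condition and is not contained in a line. In particular,*
$$c\,\frac{\log N}N\le\operatorname{Fav}(\mathcal K_N)\le C\,\frac{(\log N)^{60}}N .$$

The next result addresses a question of Mattila [M3, Problem 7] about sets of non-$\sigma$-finite length.

**Corollary 3.** *Let $\mathcal K$ be the corner Cantor set whose $k$-th generation consists of $4^k$ squares of side $r_k$, where $1/4\le r_{k+1}/r_k\le\lambda<1/2$. If $4^kr_k=O(k/(\log k)^{61})$, then $\operatorname{Fav}(\mathcal K)=0$.*

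This is sharp up to the logarithm, because $\operatorname{Fav}(\mathcal K)>0$ when $\sum(4^kr_k)^{-1}<\infty$ [M1]. When $\sum(4^kr_k)^{-2}<\infty$, the analytic capacity $\gamma(\mathcal K)$ is positive [M2]. So the classical sets with $4^kr_k\approx k^a$, $\frac12<a<1$, have positive analytic capacity and zero Favard length.

**Corollary 4.** *Under (1), $\operatorname{Fav}(E(\delta))\le C(A,\epsilon)\,\gamma(E(\delta))^{2-\epsilon}$ for all $\delta,\epsilon\in(0,1)$.*

Thus these sets satisfy the conjectured Vitushkin inequality $\operatorname{Fav}\lesssim\gamma$. We do not prove that inequality for arbitrary compact sets.

**Outline.** As in [PS, NPV], we study how many pieces of $E$ stack above a point of the projection.

1. Overlaps between the projections of well separated pieces persist at finer scales (§3).
2. Hence, if stacks stay below height $M$ for $N$ scales, then at a typical scale the projected pieces tile up to an error of about $M/N$ (§4).
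3. The directions in which the pieces tile up to an error $h$ have measure at most about $h$ (§5). As the direction turns, pieces at different heights slide at different speeds, which is incompatible with the projected density staying constant.

The use of entropy along scales is in the spirit of [HS].

## 2. Preliminaries

Implicit constants depend only on $A$, and $N$ is large in terms of $A$. Balls are closed.

**Lemma 2.1.** *If $E$ satisfies (1), it carries an ultrametric $d\le1$ with*
$$d(z,z')\le|z-z'|\le A_1d(z,z'),\qquad A_1=A_1(A).\tag{2}$$

*Proof.* Let $d(z,z')$ be the infimum of those $\rho$ for which $z$ and $z'$ are joined by a finite chain in $E$ with steps at most $\rho$. Only the second inequality needs proof.

If it fails for every $A_1$, rescale the counterexamples so that $z=0$ and $|z'|=1$, and pass to a local Hausdorff limit $E'$. At scales at most $1$, the set $E'$ is Ahlfors regular and has $\beta_{E'}\gtrsim1$. The chains, stopped on leaving $B(0,\frac12)$, subconverge to a nondegenerate continuum in $E'$. It has finite length, so it contains a rectifiable arc $\Gamma$.

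At almost every point of $\Gamma$, the arc has a tangent and $E'\setminus\Gamma$ has density zero. Lower regularity forces $\beta_{E'}\to0$ there, as in [V, Lemma 3.1]. This is a contradiction. ∎

Call a compact set *admissible* if it satisfies the regularity condition in (1) and carries an ultrametric $d\le 1$ satisfying (2). In §§2–6 we assume only that $E$ is admissible.

For $\rho\le1$, a *$\rho$-cube* is a closed $d$-ball of radius $\rho$. The $\rho$-cubes partition $E$ and lie at mutual distance at least $\rho$. The $\rho$-cube $Q$ containing $z$ satisfies
$$E\cap B(z,\rho)\subset Q\subset B(z,A_1\rho).$$
Thus $\mu(Q)\approx\rho$, and $\rho^{-1}Q$ is admissible with the same constants.

The next lemma is an additive energy estimate of a known type; compare [DZ, CT, K]. We include a proof.

**Lemma 2.2.** *There is $\alpha=\alpha(A)\in(0,1)$ such that $\int_{|\xi|\le\lambda}|\hat\mu(\xi)|^4\,d\xi\lesssim\lambda^{1-\alpha}$ for $\lambda\ge1$.*

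*Proof.* We claim that there is $\kappa>0$ with the following property. For any $\rho$-cubes $Q_1,Q_2$ and any $v\in\mathbb R^2$, some point of $Q_1+Q_2$ is at distance at least $\kappa\rho$ from $E+v$.

Otherwise, rescale and translate the cubes of a sequence of counterexamples, and take Hausdorff limits $F_1,F_2$. Each $F_i$ carries a nonzero measure of linear growth, so $\mathcal H^1(F_i)>0$. The set $F_1+F_2$ is covered by $O(1/r)$ balls of radius $r$ for every $r\le1$, so it has finite length.

Take distinct points $a_i\to a$ in $F_2$. The set $(F_1+a_i)\setminus(F_1+a)$ lies in $F_1+F_2$, within distance $|a_i-a|$ of the compact set $F_1+a$. Its length therefore tends to zero. So, with $u=a_i-a$, the set $\{z\in F_1:z+u\notin F_1\}$ has arbitrarily small length. Hence $F_1$ contains progressions $z,z+u,\dots,z+qu$ with $u\neq0$ and $q$ arbitrarily large. Approximating such a progression in the rescaled cubes contradicts (2) once $q>A_1$. This proves the claim.

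Fix $v$ and a small constant $\theta$. Let $\mathcal A_i$ be the union of those products of two $\theta^i$-cubes that contain a pair with $\operatorname{dist}(z_1+z_2,E+v)\le\theta^i$. These sets decrease with $i$. Throughout $\mathcal A_{i+1}$, this distance is less than $\kappa\theta^i/2$. By the claim and lower regularity, it is at least $\kappa\theta^i/2$ on a fixed proportion of every product of $\theta^i$-cubes. So $\mu^{\otimes2}(\mathcal A_{i+1})\le(1-c)\mu^{\otimes2}(\mathcal A_i)$.

Taking $v=z_3$ and using upper regularity in $z_4$, we obtain
$$\mu^{\otimes4}\{|z_1+z_2-z_3-z_4|\le\rho\}\lesssim\rho^{1+\alpha}.$$
Test this against a bump function at scale $\rho\approx1/\lambda$ with nonnegative Fourier transform. ∎

**Parameters.** Fix powers of two $L$ and $b$ with
$$4\log N\le L<8\log N,\qquad N^{120/\alpha}\le b<2N^{120/\alpha},$$
and put $\eta=N^{-10}$. Note that $\log b\approx L$. Let $\mathcal D_k$ be the family of $b^{-k}$-cubes. Then $\mathcal D_0=\{E\}$, and every cube has $O(b)$ children.

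**Projections.** For $t\in[0,1]$, put $\pi_t(x,y)=x+ty$. We shall use the elementary bound
$$|\{t\in[0,1]:|\pi_tz|\le\rho\}|\lesssim\rho/|z|.\tag{3}$$

Call $t$ *regular for $E$* if $|\hat\mu(\xi,t\xi)|\le\eta$ for all $|\xi|\ge\sqrt b$. Call it regular for $R\in\mathcal D_k$ if it is regular for $b^kR$. By Lemma 2.2 and a change of variables,
$$\int_0^1\int_{|\xi|\ge\sqrt b}|\hat\mu(\xi,t\xi)|^4\,d\xi\,dt\lesssim b^{-\alpha/2}\le\eta^6 .$$
Since $|\hat\mu|$ is Lipschitz, the inner integral is $\gtrsim\eta^5$ when $t$ is not regular. Hence, for every cube $R$,
$$|\{t:\ t\text{ is not regular for }R\}|\lesssim\eta.\tag{4}$$

**Grids.** Let $\omega$ be uniform in $[0,1)$, and let $\mathbb E$ denote expectation in $\omega$. Let $\mathcal I_r$ consist of the intervals $\omega+b^{-r}[i,i+1)$, $i\in\mathbb Z$. For a cube $Q$, define the step function
$$f_{Q,r}=\frac{\mu(Q\cap\pi_t^{-1}I)}{|I|}\quad\text{on each }I\in\mathcal I_r .$$
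For $z\in Q\in\mathcal D_k$, write
$$F(k,r)=F(k,r)(z)=f_{Q,r}(\pi_tz).$$
This is positive for $\mu$-almost every $z$. We suppress the dependence on $t$ and $\omega$.

## 3. Overlaps persist

**Lemma 3.1.** *Let $r\ge k+7$ and $M\ge1$. Let $P\in\mathcal D_{k+6}$ and $R\in\mathcal D_{r-1}$ lie in different cubes of $\mathcal D_{k+1}$. Put*
$$\operatorname{Cor}(P,R)=\sum_{I\in\mathcal I_{r-1}}\Big|\int_I\min(f_{P,r+1},M)\,(f_{R,r+1}-f_{R,r})\Big| .$$
*Then*
$$\int_{\{t\text{ regular for }R\}}\mathbb E\operatorname{Cor}(P,R)\,dt\lesssim\eta M\,\frac{\mu(P)\mu(R)}{\operatorname{dist}(P,R)} .$$

*Proof.* The expectation is unchanged by translating $E$, so assume $0\in P$. Dilate by $b^{r-1}$. The three grids now have lengths $1,b^{-1},b^{-2}$; call the intervals of the last one *fine*. The cube $R$ has size and mass $\approx1$. The cube $P$ has size and mass $\approx\ell:=b^{r-k-7}\ge1$. Also $\Delta:=\operatorname{dist}(P,R)\ge b^5\ell$.

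Fix $z_R=(x_R,y_R)\in R$. The correlation vanishes unless $|\pi_tz_R|\lesssim\ell$. If this happens for some $t$, then $|y_R|\approx\Delta$, and the relevant $t$ are covered by $O(\ell)$ disjoint intervals $W$ of length $1/\Delta$. Discard those $W$ that contain no regular direction. In each remaining $W$, fix a regular $t_0$.

For $t\in W$, only the $O(1)$ unit intervals $I$ within bounded distance of $\pi_{t_0}z_R$ contribute. The contribution of $I$ is
$$\Big|\int_R\psi_t(\pi_tz)\,d\mu(z)\Big|,$$
where $\psi_t$ is $1_I\min(f_{P,r+1},M)$ minus its averages on the grid intervals of length $1/b$. The function $\psi_t$ is constant on fine intervals, and $|\psi_t|\le M$. We make two replacements.

*First, replace $\psi_t$ by $\psi_{t_0}$.* Between $t_0$ and $t$, the projection of a point of $P$ moves by $O(b^{-5})$. It therefore changes fine interval with probability $O(b^{-3})$. Since $f_{R,r+1}\lesssim b^2$, the expected error is
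$$\lesssim b^{-1}\mu\{z\in P:|\pi_t(z-z_R)|\lesssim1\}.$$
By (3), its integral over all $t$ is $\lesssim b^{-1}\ell/\Delta$.

*Second, for $z\in R$, replace $\pi_tz$ by $\pi_{t_0}z+u$, where $u=(t-t_0)y_R$.* The two numbers differ by $O(b^{-5})$. So the expected error is $O(Mb^{-3})$, and its total integral is $\lesssim Mb^{-3}\ell/\Delta$.

As $t$ runs over $W$, the variable $u$ runs over an interval of length $O(1)$. By Cauchy–Schwarz and Plancherel, the integral over $W$ of what remains is
$$\lesssim\Delta^{-1}\big\|\widehat{\psi_{t_0}}(\xi)\,\widehat{\mu|_R}(\xi,t_0\xi)\big\|_{L^2(d\xi)} .$$
The range $|\xi|\ge\sqrt b$ contributes $O(\eta M)$ to this norm, by regularity. The primitive of $\psi_{t_0}$ vanishes outside $I$ and is bounded by $M/b$, so the range $|\xi|<\sqrt b$ contributes $O(Mb^{-1/2})$. Summing over the $O(\ell)$ intervals $W$ proves the lemma. ∎

Given $M$, call $I\in\mathcal I_r$ *crowded* if the cubes of $\mathcal D_r$ whose projections meet $I$ have total mass greater than $M|I|$. Let $\Lambda_r\subset\mathbb R$ be the complement of all crowded intervals of generations $0,\dots,r$. These sets decrease with $r$, and $f_{E,r}\le M$ on $\Lambda_r$.

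**Proposition 3.2.** *Let $K\le N$, $1\le M\le N^2$ and $6\le j\le16$. For all $t$ outside a set of measure $O(N^{-4})$,*
$$\sum_{k=0}^K\mathbb E\int_{\pi_t^{-1}\Lambda_{k+j+1}}\frac{F(k+6,k+j)}{F(k,k+j)}\,\big[F(k,k+j+1)-F(k+1,k+j+1)\big]\,d\mu\lesssim LM.\tag{5}$$

*Proof.* Let $\mathcal P_k$ be the set of ordered pairs $(P,P')$ of cubes of $\mathcal D_{k+6}$ lying in different children of a common $Q\in\mathcal D_k$. Put $a_P=f_{P,k+j}/f_{Q,k+j}$, with $0/0=0$. Then $\sum_{P\subset Q}a_P\le1$. Define
$$Z_r=\sum_{0\le k\le r-j-1}\ \sum_{(P,P')\in\mathcal P_k}\int_{\Lambda_r}a_Pf_{P,r}f_{P',r}.$$
The products $P\times P'$ are pairwise disjoint, so
$$Z_r\le\int_{\Lambda_r}f_{E,r}^2\lesssim M.$$

Let $\mathrm{New}_r$ be the part of $Z_r$ with $k=r-j-1$. The left side of (5) is $\mathbb E\sum_{k\le K}\mathrm{New}_{k+j+1}$. We show that the terms already present in $Z_r$ lose little when $r$ increases by one.

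Fix $I\in\mathcal I_{r-1}$ with $I\subset\Lambda_{r-1}$. The weights $a_P$ appearing in $Z_r$ are constant on $I$. Let $n(Q)$ be the number of cubes of $\mathcal D_{r-1}$ inside $Q$ whose projections meet $I$. Then $n(E)\lesssim M$.

Call $P\in\mathcal D_{k+6}$ *dominant* if $n(P)>n(Q)/2$, where $Q\in\mathcal D_k$ contains $P$. Each $Q$ has at most one dominant $P$. As in the heavy path decomposition of a tree, a point projecting into $I$ lies in only $O(1+\log M)=O(L)$ non-dominant cubes of generations $6,\dots,r-1$.

Define new weights $c_{PP'}$ on $I$. If neither cube is dominant, put $c_{PP'}=a_P$. If $P$ is dominant, put $c_{PP'}=a_P+a_{P'}$ and $c_{P'P}=0$. Using these weights does not change sums that are symmetric in $P,P'$. Moreover $\sum_Pc_{PP'}\le1$, and this sum vanishes when $P'$ is dominant. So, summing over the pairs present in $Z_r$,
$$\sum c_{PP'}f_{P',r+1}\lesssim Lf_{E,r+1}\quad\text{on }I.\tag{6}$$

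Put $g_P=\min(f_{P,r+1},M)$, which equals $f_{P,r+1}$ on $\Lambda_{r+1}$. Then
$$\int_{I\cap\Lambda_{r+1}}f_{P,r+1}f_{P',r+1}\ge\int_Ig_Pf_{P',r+1}-M\int_{I\setminus\Lambda_{r+1}}f_{P',r+1}.$$
Since $1_{\Lambda_r}f_{P',r}$ is constant on the intervals of $\mathcal I_r$, we also have
$$\int_Ig_Pf_{P',r}\ge\int_{I\cap\Lambda_r}f_{P,r}f_{P',r}-\int_{(I\cap\Lambda_r)\setminus\Lambda_{r+1}}f_{P,r+1}f_{P',r}.$$

Multiply by $c_{PP'}$ and sum over the pairs and over $I$. The first subtracted term is controlled by (6). For the second, use
$$\sum f_{P,r+1}f_{P',r}\le f_{E,r+1}f_{E,r}\le Mf_{E,r+1}\quad\text{on }\Lambda_r.$$
The result is
$$Z_{r+1}\ge Z_r+\mathrm{New}_{r+1}-CLM\,\mu\big(\pi_t^{-1}(\Lambda_{r-1}\setminus\Lambda_{r+1})\big)-\mathrm{Err}_r,$$
where
$$\mathrm{Err}_r=\sum_{I\subset\Lambda_{r-1}}\sum_{(P,P')}\Big|\int_Ig_P\,(f_{P',r+1}-f_{P',r})\Big| .$$
Summing over $j\le r\le K+j$ gives $\sum\mathrm{New}_{r+1}\lesssim LM+\sum\mathrm{Err}_r$.

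To bound the errors, split each $P'$ into cubes $R\in\mathcal D_{r-1}$, and fix $k,r,R$.

- The relevant $P$ satisfy $b^{-k-1}\le\operatorname{dist}(P,R)\lesssim b^{-k}$, so $\sum_P\mu(P)/\operatorname{dist}(P,R)\lesssim L$. By Lemma 3.1, the directions regular for $R$ contribute $O(\eta LM\mu(R))$ to $\int\mathbb E\,\mathrm{Err}_r\,dt$.
- In any direction, only $O(M)$ cubes $P$ have projections meeting a given $I\subset\Lambda_{r-1}$. By (4), the remaining directions contribute $O(\eta M^2\mu(R))$.

Summing over $R$ and the $O(N^2)$ pairs $(k,r)$ gives $\int_0^1\mathbb E\sum_r\mathrm{Err}_r\,dt\lesssim N^{-4}$. So $\mathbb E\sum_r\mathrm{Err}_r\le1$ outside a set of measure $O(N^{-4})$. ∎

## 4. Low stacks force approximate tiling

For $R\in\mathcal D_k$, define
$$\operatorname{cost}(R,t)=\frac1{\mu(R)}\,\mathbb E\int_R\Big(\log\frac{F(k,k+17)}{F(k,k+6)}+\log\frac{F(k,k+15)}{F(k+9,k+15)}\Big)d\mu .\tag{7}$$
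For every $\omega$, both terms have nonnegative integral. The first measures how far the projected density of $R$ is from being locally constant. The second measures the overlap between the projections of its subcubes. The cost is unchanged when $R$ is rescaled to generation $0$.

We shall use the standard inequality
$$\int(\sqrt f-\sqrt g)^2\le\int f\log(f/g)\qquad\Big(f,g\ge0,\ \int f=\int g\Big).\tag{8}$$

Fix $1\le K\le N$ and $1\le M\le N^{3/2}$. Call $z\in E$ *light* for the direction $t$ if
$$\mu\{z':|\pi_tz'-\pi_tz|\le\rho\}\le M\rho\quad\text{for all }\rho\ge b^{-K}.$$
Let $\mathcal T=\mathcal T(t)$ be the family of cubes of generations $0,\dots,K$ that contain a light point. It is closed under taking ancestors and does not depend on $\omega$.

**Proposition 4.1.** *For all $t$ outside a set of measure $O(N^{-4})$,*
$$\sum_{R\in\mathcal T}\mu(R)\operatorname{cost}(R,t)\lesssim L^3M .$$

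*Proof.* Apply Proposition 3.2 for all $6\le j\le16$, with threshold $CM$ in place of $M$. If $C$ is large, then $\pi_tQ\subset\Lambda_k$ for every $Q\in\mathcal T\cap\mathcal D_k$.

Fix $j$. For $Q\in\mathcal D_k$, write $r=k+j+1$ and put
$$V_j(Q)=\mathbb E\int_Q\log\frac{F(k,r)}{F(k,r-1)}\,d\mu,\qquad H_j(Q)=\mathbb E\int_Q\log\frac{F(k,r)}{F(k+1,r)}\,d\mu .$$
Both are nonnegative. Let $V$ and $H$ be their sums over $\mathcal T$.

*Comparing $V$ with $H$.* Put $U(Q)=\mathbb E\int_Q\log F(k,k+j)\,d\mu$. Then $|U(Q)|\lesssim L\mu(Q)$, by Jensen's inequality and the bound $F(k,k+j)\lesssim b^j$. Also
$$V_j(Q)-H_j(Q)=\sum_{Q'\text{ child of }Q}U(Q')-U(Q).$$
This telescopes over $\mathcal T$, so
$$V\le H+CL.\tag{9}$$

*Bounding $H$.* Put $\chi_k=1-F(k+1,r)/F(k,r)\in[0,1]$. Fix $Q$ and $I\in\mathcal I_r$, and let $p_i$ be the proportions of $\mu(Q\cap\pi_t^{-1}I)$ belonging to the $O(b)$ children of $Q$. On $Q\cap\pi_t^{-1}I$, the integrand of $H_j$ has mean $\sum p_i\log(1/p_i)$, and $\chi_k$ has mean $\sum p_i(1-p_i)$. Treating the terms with $p_i<b^{-3}$ separately, we get
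$$H_j(Q)\lesssim L\,\mathbb E\int_Q\chi_k\,d\mu+\mu(Q)/b.\tag{10}$$

Fix $z$. Consider the event that the interval of $\mathcal I_r$ containing $\pi_tz$ lies in the middle half of its parent. It has probability $1/2$. It is independent of $\omega\bmod b^{-r}$, and hence of $\chi_k(z)$. On this event, lower regularity gives $F(k+6,r-1)\gtrsim1$.

Let $0<\theta\le1/4$. On the same event, $\chi_k$ is at most $C/\theta$ times the $k$-th integrand of (5), extended by zero, except in two cases.

- *The point $\pi_tz$ lies in $\Lambda_k\setminus\Lambda_r$.* For each $z$ and $\omega$, this happens for at most $17$ values of $k$.
- *We have $F(k,r)<\theta F(k,r-1)$.* If $f<\theta g$, then $f\le4\theta(\sqrt f-\sqrt g)^2$. So by (8), these points of $Q$ have expected mass at most $4\theta V_j(Q)$.

Combining this with (5) and (10) gives
$$H\lesssim L\,(\theta^{-1}LM+1+\theta V).$$
Choose $\theta=c/L$ with $c$ small and use (9). This yields $H+V\lesssim L^3M$.

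Finally, for $R\in\mathcal D_k$,
$$\mu(R)\operatorname{cost}(R,t)=\sum_{j=6}^{16}V_j(R)+\sum_{i=0}^8\ \sum_{Q\in\mathcal D_{k+i},\,Q\subset R}H_{14-i}(Q).$$
Sum over $R\in\mathcal T$. The cubes $Q\notin\mathcal T$ that occur have bounded overlap, since each lies within eight generations of a cube of $\mathcal T$. By (10) they contribute $O(L)$. ∎

## 5. Few directions tile approximately

**Proposition 5.1.** *For every cube $R$ and every $h\ge1/N$,*
$$|\{t\in[0,1]:\operatorname{cost}(R,t)\le h\}|\lesssim L^{52}h .$$

*Proof.* Rescale so that $R=E$, and assume $h\le L^{-52}$. By Markov's inequality and Fubini's theorem, it suffices to fix $\omega$ and bound the measure of the set $G$ of directions for which (7), without the expectation, is at most $2h$.

### Step 1. Choosing a point

For $t\in G$, write $f=f_{E,17}$ and $\bar f=f_{E,6}$. For each $I\in\mathcal I_{15}$ of positive projected mass, let $P(I)\in\mathcal D_9$ maximise $\mu(P\cap\pi_t^{-1}I)$, with ties broken in a fixed order. Call $z$ *stray* if $\pi_tz\in I$ but $z\notin P(I)$.

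Every probability vector satisfies $1-\max p_i\le\sum p_i\log(1/p_i)$. So the stray points have mass $O(h)$. By this and (8), the measure
$$\nu_t=\big(\sqrt f-\sqrt{\bar f}\big)^2\,ds+(\pi_t)_\#(\mu|_{\rm stray})$$
has total mass $O(h)$.

We claim that for a set of $z$ of mass at least $\mu(E)/2$, the following holds:

$(\ast)$ The function $\bar f$ equals a constant $m_t>0$ on $[\pi_tz-b^{-7},\pi_tz+b^{-7}]$, and
$$\nu_t([\pi_tz-\rho,\pi_tz+\rho])\lesssim hm_t\rho\qquad\text{for }b^{-8}\le\rho\le b^{-7}.$$

Let $\mathcal B$ be the set of $s$ that either lie within $2b^{-7}$ of an endpoint of $\mathcal I_6$, or satisfy $\nu_t([s-\rho,s+\rho])>C_1h\bar f(s)\rho$ for some $\rho\le2b^{-7}$. The Hardy–Littlewood inequality on each interval of $\mathcal I_6$ gives $\int_{\mathcal B}\bar f\lesssim1/b+1/C_1$. Since $\|f-\bar f\|_1\lesssim\sqrt h$, we have $\int_{\mathcal B}f\le\mu(E)/2$ when $C_1$ is large. If the interval of $\mathcal I_{17}$ containing $\pi_tz$ has positive mass and is not contained in $\mathcal B$, then $z$ satisfies $(\ast)$. This proves the claim.

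By Fubini's theorem, some fixed $z\in E$ satisfies $(\ast)$ for at least half of $G$. Replace $G$ by that subset. Translate so that $z=0$, translating the grid accordingly for each $t$.

### Step 2. Choosing a tube

Put
$$T_t(\rho)=\{z\in E:|\pi_tz|\le\rho\},\qquad D_t(\rho)=\max_{z\in T_t(\rho)}|z|.$$
For $t\in G$ and $b^{-8}\le\rho\le b^{-7}$, property $(\ast)$ gives $\mu(T_t(\rho/2))\lesssim m_t\rho\lesssim\mu(T_t(\rho))$. Hence, by Ahlfors regularity,
$$1\lesssim m_t\lesssim b^6,\qquad m_t\rho\lesssim D_t(\rho)\lesssim1 .$$

Consider the radii $b^{-7}L^{-i}$ lying in $[b^{-8},b^{-7}]$. Along them, $D_t$ changes by a total factor $O(b^8)$. So one of them, $\rho\ge Lb^{-8}$, satisfies
$$D_t(\rho)\le L^9D_t(\rho/L).\tag{11}$$

Split $G$ into $O(L^3)$ classes on which this $\rho$ is fixed, $D/2<D_t(\rho)\le D$ for a fixed power of two $D$, and $m_t$ is fixed up to a factor $2$. Let $G_1$ be one class, with $m_t\approx m$. It suffices to show that $|G_1|\lesssim L^{49}h$.

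Consider the dyadic intervals $W\subset[0,1]$ of length $\min(1,\rho/D)$ that meet $G_1$. If $t\in G_1\cap W$ and $t'\in W$, then $T_t(\rho)\subset T_{t'}(2\rho)$, so $\mu(T_{t'}(2\rho))\gtrsim m\rho$. On the other hand, (3) gives
$$\int_0^1\mu(T_{t'}(2\rho))\,dt'\lesssim\int\min(1,\rho/|z|)\,d\mu\lesssim L\rho .$$
So these intervals have total length $O(L/m)$. It remains to prove that
$$|G_1\cap W|\lesssim L^{48}hm\,|W|.\tag{12}$$
We may assume $hm\le L^{-48}$.

### Step 3. The height function

Fix $t\in G_1\cap W$, and take $m=m_t$. On $B(0,D)$, use the normalised measure $\sigma=\mu/(m\rho)$ and the coordinates
$$X(z)=\pi_tz/\rho,\qquad y(z)=(\text{second coordinate of }z)/D\in[-1,1].$$

For each $I\in\mathcal I_{15}$ of positive mass, choose a point of $P(I)\cap\pi_t^{-1}I$. Let $\zeta(s)$ be this point when $\rho s\in I$ and $|s|\le1/2$. For all other $s$, put $\zeta(s)=0$. Then $|\zeta|\le D$. Let $Y(s)=y(\zeta(s))$. We record two facts.

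- By $(\ast)$, the intervals of zero mass correspond to a subset of $[-\frac12,\frac12]$ of measure $O(h)$. On the rest of $[-\frac12,\frac12]$, we have $|\pi_t\zeta(s)-\rho s|\le b^{-15}$.
- Almost every non-stray $z$ with $|X(z)|\le1/2$ satisfies $|z-\zeta(X(z))|\lesssim b^{-9}$. In particular, $|y(z)-Y(X(z))|\lesssim1/b$.

We use the norm
$$\|g\|^2=\int g(s)^2e^{-L|s|}\,ds .$$
Translations by $O(1/L)$ change it by a bounded factor. For bounded $g$, the region $|s|>1/4$ contributes $O(h)$ to $\|g\|^2$.

Fix a smooth even probability density $\varphi$ supported in $[-1,1]$, and let $\varphi_a=a^{-1}\varphi(\cdot/a)$. Put
$$Y_a=Y*\varphi_a,\qquad p(a)=\|Y-Y_a\|,\qquad\Omega(a)=\sup_{|u|\le a}\big\|D^{-1}d(\zeta(\cdot+u),\zeta(\cdot))\big\| .$$

Split a translation into equal steps. Since $d$ is an ultrametric, $d^2$ satisfies the triangle inequality. Therefore
$$\Omega(a')^2\gtrsim\frac{a'}a\,\Omega(a)^2\qquad(0<a'\le a\le6/L).\tag{13}$$

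Next we show that
$$\Omega(a)^2\gtrsim L^{-18}a/m\qquad(0<a\le6/L).\tag{14}$$
Take $z_0=0$, and take $z_1\in T_t(\rho/L)$ with $|z_1|=D_t(\rho/L)$. By (11), $|z_1|\gtrsim L^{-9}D$. Choose $\rho'\approx\rho/L$ with $\rho'\le\min(|z_1|/8,\rho/(2L))$, and put
$$\Sigma_i=\{|s|\le3/L:\zeta(s)\in B(z_i,2\rho')\},\qquad i=0,1.$$
The set $\rho\Sigma_i$ contains the intervals of $\mathcal I_{15}$ into which the non-stray points of $B(z_i,\rho')$ project. Hence, by $(\ast)$,
$$\frac c{Lm}-Ch\le\int_{\Sigma_i}\frac{f(\rho s)}m\,ds\le2|\Sigma_i|+Ch .$$
So $|\Sigma_i|\gtrsim1/(Lm)$. Every point of the plane is at distance at least $|z_1|/4$ from one of the two balls $B(z_i,2\rho')$. Therefore
$$\frac{L^{-20}}m\lesssim\iint_{[-3/L,3/L]^2}\frac{d(\zeta(s),\zeta(s'))^2}{D^2}\,ds\,ds'\lesssim\frac{\Omega(6/L)^2}L .$$
Together with (13), this proves (14).

Put $a_0=L^{-20}$. We claim that
$$p(a)\lesssim\Omega(a)\lesssim p(a)+\sqrt h\qquad(0<a\le a_0).\tag{15}$$
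The first inequality follows from (2). For the second, the first fact above and the bound $\rho/D\lesssim1/m$ give
$$D^{-1}d(\zeta(s+u),\zeta(s))\lesssim|Y(s+u)-Y(s)|+|u|/m+\sqrt h$$
for $|u|\le a$ and all $s$ outside a set of weighted measure $O(h)$. Also
$$\|Y(\cdot+u)-Y\|\lesssim p(a)+|u|\,\|Y_a'\|,\qquad\|Y_a'\|\lesssim\Omega(a)/a,$$
and $a/m\le\Omega(a)$ by (14). So for $0<\theta<1$, using (13),
$$\sqrt\theta\,\Omega(a)\lesssim\Omega(\theta a)\lesssim p(a)+\theta\,\Omega(a)+\sqrt h .$$
Taking $\theta$ to be a small constant proves (15).

Finally, put $a_1=b^{-16}/\rho$. Apart from the two cuts at $\pm1/2$, the function $Y$ is constant on the intervals of a grid of length $ba_1$. Hence
$$p(a_1)^2\lesssim1/b\le h.\tag{16}$$

### Step 4. A second direction controls the height function

We claim the following. Let $a_1\le a\le a_0$ and $t'\in G_1$, and suppose that $\tau=(t'-t)D/\rho$ satisfies $0<|\tau|\le a/2$. Then
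$$\|Y_a-Y_{a/2}\|\lesssim\frac a{|\tau|}\sqrt h+\frac{|\tau|}a\,\Omega(a).\tag{17}$$

For $|s|\le1/4$, define
$$\varepsilon(s)^2=b^{-2}+\frac{(\nu_t+\nu_{t'})\big(\rho[s-4a,s+4a]\big)}{m\rho a}.$$
By $(\ast)$, $\int_{|s|\le1/4}\varepsilon^2\lesssim h$. By (13), $\Omega(3a)\lesssim\Omega(a)$. So (17) follows from the pointwise bound
$$|Y_a(s)-Y_{a/2}(s)|\lesssim\frac a{|\tau|}\,\varepsilon(s)+\frac{|\tau|}{a^2}\int_{|u|\le3a}|Y(s+u)-Y(s)|\,du .\tag{18}$$
This is trivial if $\varepsilon(s)>1$, so assume $\varepsilon(s)\le1$.

Suppose that $g(X,y)$ vanishes for $|X-s|>3a$, is $O(1)$, and has Lipschitz constants $O(1/a)$ in $X$ and $O(1)$ in $y$. Then
$$\int g(X,y)\,d\sigma=\int g(s',Y(s'))\,ds'+O(a\varepsilon(s)).\tag{19}$$
Indeed, the stray points contribute $O(a\varepsilon^2)$. For the other points, replacing $y$ by $Y(X)$ and averaging $X$ over the rescaled intervals of $\mathcal I_{17}$ costs $O(a/b)$. Replacing the resulting density $f/m$ by $1$ costs $O(a\varepsilon)$, by Cauchy–Schwarz.

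Let $\psi$ be the compactly supported primitive of $\varphi-\varphi_{1/2}$. It is odd, so $\int\psi=0$. Put $v=Y(s)$. We have $\pi_{t'}z/\rho=X+\tau y$, and both $T_t(\rho)$ and $T_{t'}(\rho)$ lie in $B(0,D)$. So (19) and its analogue for $t'$ give
$$\int\psi\Big(\frac{s-X}a\Big)d\sigma=O(a\varepsilon),\qquad\int\psi\Big(\frac{s+\tau v-(X+\tau y)}a\Big)d\sigma=O(a\varepsilon).$$

By Taylor's formula and $|y-v|\le2$, the first integrand minus the second equals
$$\frac\tau a\,\psi'\Big(\frac{s-X}a\Big)(y-v)+O\Big(\frac{\tau^2}{a^2}\,|y-v|\,\vartheta\Big(\frac{s-X}a\Big)\Big).$$
Here $\vartheta\ge0$ is a Lipschitz function equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Integrate against $\sigma$, apply (19) to both terms, and divide by $|\tau|$. Since
$$\frac1a\int\psi'\Big(\frac{s-s'}a\Big)(Y(s')-v)\,ds'=Y_a(s)-Y_{a/2}(s),$$
we obtain (18), and hence (17).

### Step 5. Counting directions

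Put $\tilde p(a)=p(a)+L^5\sqrt h$. By (14), (15) and (16),
$$\tilde p(a_1)^2\lesssim L^{48}hm\,\tilde p(a_0)^2 .\tag{20}$$
We show that this decay can occur only at scales where $G_1$ has gaps.

There are $O(L)$ dyadic scales $a\in(a_1,a_0]$. Call $a$ *rich* if some $t'\in G_1$ has $aL^{-3}\le|\tau|\le aL^{-2}$, and *poor* otherwise. If $a$ is rich, then (17) and (15) give
$$\tilde p(a/2)\ge(1-CL^{-2})\,\tilde p(a).$$
The product of all these factors is at least $1/2$.

Now let $a,a/2,\dots,2^{1-q}a$ be a maximal run of $q$ poor scales. By (13) and (15),
$$\tilde p(2^{-q}a)^2\ge c\,2^{-q}\,\tilde p(a)^2 .$$
So (20) implies
$$\prod_{\text{runs}}c\,2^{-q}\lesssim L^{48}hm.\tag{21}$$

For such a run, no $t'\in G_1$ has $|t'-t|\in[r_-,r_+]$, where
$$r_+=aL^{-2}\rho/D\le|W|,\qquad r_-=2^{1-q}r_+/L .$$
Both numbers are powers of two. The ranges $[r_-,r_+]$ of different runs are disjoint, because a distance witnessing an intermediate rich scale separates them.

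Say that a dyadic interval *branches* if both its halves meet $G_1$. Inside the dyadic interval of length $r_+$ containing $t$, the set $G_1$ meets at most three dyadic intervals of length $r_-$. There are $q-1+\log_2L$ dyadic intervals containing $t$ with length in $(r_-,r_+]$, and so at most two of them branch.

Let $n(t)$ be the number of non-branching intervals obtained in this way from all the runs. Since $8/L\le c$, inequality (21) gives
$$2^{-n(t)}\le\prod_{\text{runs}}\frac8L\,2^{-q}\lesssim L^{48}hm\qquad\text{for every }t\in G_1\cap W .$$

We finish as in the proof of Kraft's inequality. Place unit mass on $W$ and pass it down the dyadic tree, sharing it equally among the halves that meet $G_1$. At a sufficiently deep level, an interval $J$ containing $t\in G_1$ receives mass at least $2^{n(t)}|J|/|W|$. Summing over these $J$ gives (12). ∎

## 6. Proof of Theorem 1

**Proposition 6.1.** *Let $K$, $M$ and $\mathcal T(t)$ be as in §4, and let $c_1>0$. The set of $t$ for which the cubes of $\mathcal T(t)\cap\mathcal D_K$ have total mass at least $c_1\mu(E)$ has measure $O_{c_1}(L^{55}M/K)$.*

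*Proof.* For such $t$, we have $\sum_{R\in\mathcal T}\mu(R)\ge c_1K\mu(E)$. Put $h=CL^3M/K\ge1/N$, with $C$ large. If $t$ is outside the exceptional set of Proposition 4.1, Markov's inequality gives
$$\sum_{k=0}^K\sum_{R\in\mathcal D_k}\mu(R)\,1_{\{\operatorname{cost}(R,t)\le h\}}\ge c_1K\mu(E)/2 .$$
By Proposition 5.1, the integral of the left side over $t\in[0,1]$ is $O(KL^{52}h)$. ∎

We now prove the theorem. Let $K_1=\lfloor N/\log_2b\rfloor$ and $\delta=b^{-K_1}\ge2^{-N}$. Fix a point in each cube of $\mathcal D_{K_1}$. For each $t$, select greedily, in a fixed order, a maximal family of these cubes whose chosen points have $\delta$-separated projections. Let $S_t$ be the union of the selected cubes. Then
$$|\pi_tE(\delta)|\lesssim\mu(S_t),\qquad\mu(S_t\cap\pi_t^{-1}J)\lesssim|J|\quad\text{for intervals }J\text{ with }|J|\ge\delta.\tag{22}$$

We show that
$$\phi:=\int_0^1\mu(S_t)\,dt\lesssim L^{58}/N.$$
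Applying this to four rotations of $E$ proves the theorem. We may assume $\phi\ge1/N$.

Let $\mathbf P$ be the probability measure $\phi^{-1}1_{S_t}(z)\,d\mu(z)\,dt$. For $z\in R\in\mathcal D_k$, put
$$w_k(z,t)=w(R,t)=\mu(S_t\cap R)/\mu(R)\le1 .$$
Jensen's inequality gives $\int\log w_0\,d\mathbf P\ge\log(\phi/\mu(E))\ge-CL$. Let $K=\lfloor K_1/L\rfloor\approx N/L^2$. By pigeonholing, there is $k\le K_1-K$ with
$$\int\log(w_{k+K}/w_k)\,d\mathbf P\le C .$$

Condition on $t$ and on the cube $R\in\mathcal D_k$ containing $z$. The conditional mean of this integrand is the relative entropy of $\mu(\cdot\mid S_t\cap R)$ with respect to $\mu(\cdot\mid R)$, on the partition $\mathcal D_{k+K}$. In particular it is nonnegative.

Call $(R,t)$ *good* if this relative entropy is at most $2C$ and $w(R,t)\ge c/N$. Since $\mathbf P(w_k<c/N)\le c\,\mu(E)$, the good pairs have probability at least $1/4$ when $c$ is small.

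Let $(R,t)$ be good, with $w\le w(R,t)<2w$ for a power of two $w$. Consider the light points of the admissible set $b^kR$, with parameters $K$ and $M=C_2/w\lesssim N$. By Vitali's covering lemma, the projections of the non-light points of $R$ are covered by intervals of length at least $\delta$ and total length $O(\mu(R)/M)$. If $C_2$ is large, (22) shows that these points carry at most half of $\mu(S_t\cap R)$.

So the union $\Sigma$ of the cubes of $\mathcal D_{k+K}$ containing a light point of $R$ satisfies $\mu(\Sigma\mid S_t\cap R)\ge1/2$. The log-sum inequality gives
$$2C\ge\tfrac12\log\frac1{\mu(\Sigma\mid R)}-\log2,$$
and hence $\mu(\Sigma\mid R)\gtrsim1$.

By Proposition 6.1 applied to $b^kR$, for fixed $R$ and $w$ the set of such $t$ has measure $O(L^{55}/(wK))$. There are $O(L)$ values of $w$. Therefore
$$\frac\phi4\le\sum_{R\in\mathcal D_k}\mu(R)\int_{\{t:\,(R,t)\text{ good}\}}w(R,t)\,dt\lesssim\frac{L^{56}}K\approx\frac{L^{58}}N .\qquad∎$$

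## 7. Proofs of the corollaries

*Corollary 2.* The open set condition gives Ahlfors regularity [H]. Every ball centred on the set, of radius at most its diameter, contains a similar copy of the set of comparable size. Since the set is not contained in a line, $\beta\gtrsim1$ at all points and scales. So Theorem 1 applies. Finally, $\mathcal K_N$ lies in the $\sqrt2\,4^{-N}$-neighbourhood of the four-corner set, and the lower bound for $\mathcal K_N$ is [BV]. ∎

*Corollary 3.* The sequence $\ell_k=4^kr_k$ is nondecreasing and $O(k)$. So $\ell_{2n}\le4\ell_n$ for infinitely many $n$. For such $n$, form the corner Cantor set that uses the ratios $r_{k+1}/r_k$ for $n\le k<2n$, and the ratio $1/4$ thereafter. Normalised to diameter $1$, it satisfies (1) with $A$ depending only on $\lambda$.

The part of $\mathcal K$ in each square of generation $n$ is similar, with ratio $\approx r_n$, to a subset of the $C4^{-n}$-neighbourhood of this set. By Theorem 1 and subadditivity,
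$$\operatorname{Fav}(\mathcal K)\lesssim4^nr_n\,\frac{(\log n)^{60}}n\longrightarrow0 .\qquad∎$$

*Corollary 4.* We use the following known bound [T, Chapter 4]. For every probability measure $\nu$ on a compact set $S$,
$$\gamma(S)\gtrsim\Big(\int\!\!\int_0^\infty\Big(\frac{\nu(B(z,r))}r\Big)^2\frac{dr}r\,d\nu(z)\Big)^{-1/2}.$$
Let $\nu$ be the convolution of $\mu/\mu(E)$ with the uniform distribution on $B(0,\delta)$. Then $\nu(B(z,r))\lesssim\min(r^2/\delta,\,r,\,1)$. Hence $\gamma(E(\delta))\gtrsim(\log(2/\delta))^{-1/2}$, and the claim follows from Theorem 1. ∎
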